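\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[noend,ruled,linesnumbered]{algorithm2e}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Split}{\operatorname{Split}}
\newcommand{\Top}{\operatorname{Top}}

\title{Constant-Time Priority Queues and Linear-Time Sorting\\ on Wide Words, Without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Integer priority queues can be much faster than comparison-based ones, and they are the reason rank predictions speed up a priority queue. The fastest ones rely on random hashing. We show that randomness is unnecessary for reaching constant time on wide words. For every fixed $\eps>0$, we sort $n$ integers of $w\ge\log^{2+\eps}n$ bits deterministically in $O(n)$ time and space on a word RAM. This matches the expected time of signature sort (1995), in a range where the best general deterministic bound was $O(n\log\log n)$ (Han, 2002). It follows that a deterministic linear-space priority queue can hold $2^{w^{1/2-\eps}}$ keys with worst-case constant time for every operation, compared with $w^{O(1)}$ keys previously. The main idea is to hash each key according to its position in the input, and to recover the frequent prefixes from the hash values by algebraic decoding.
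\end{abstract}

\section{Introduction}

A priority queue that only compares its keys must spend $\Omega(\log n)$ time on some operation. Integer keys escape this bound, and rank predictions carry the advantage over to arbitrary keys. In this way, Benomar and Coester \cite{BC} obtain a learning-augmented queue with $O(\log\log N)$ amortized time under perfect predictions, where $N$ counts all keys ever inserted. They ask whether constant time is possible. As they observe, this is a question about integer priority queues, for which the best general solution is randomized.

By a theorem of Thorup \cite{Th}, it is also a question about sorting integers in linear time. Radix sort does so when the word length is $w=O(\log n)$. For $w\ge\log^{2+\eps}n$, the signature sort of Andersson, Hagerup, Nilsson and Raman \cite{AHNR} does so in expectation. It replaces pieces of keys by random hash values, and no deterministic algorithm of the same speed was known. We give one.

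\subsection{Problem definition}

We use the standard word RAM. Words have $w\ge\log n$ bits, with $w$ a power of two. Addition, subtraction, multiplication, comparisons, shifts and bitwise operations take constant time. As for fusion trees \cite{FW,PT}, the program may use a fixed number of constants depending only on $w$. Space is counted in words, and logarithms are binary.

\paragraph{Integer keys}
A key is an arbitrary $w$-bit integer, and keys may repeat. A priority queue supports FindMin, ExtractMin, Insert, Delete and DecreaseKey. The last two receive a pointer to the element.

\paragraph{Rank predictions}
In the model of \cite{BC}, the keys are distinct and can only be compared. Each key $u$ arrives with an integer $\widehat R(u)$, stored in a word, which predicts its rank $R(u)$ among all $N$ keys. The number $n$ of keys held at one time may be much smaller than $N$.

\subsection{Our results}

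\begin{theorem}\label{thm:main}
Let $n\ge2$ and $\kappa=w/\log^2 n$. If $\kappa\ge\log^{40}w$, then $n$ integers of $w$ bits can be sorted deterministically in $O(n)$ space and time
\[
O\left(n\,\frac{\log w}{\log\kappa}\right).
\]
In particular, for every fixed $\eps>0$, the time is $O(n)$ whenever $w\ge\log^{2+\eps}n$.
\end{theorem}

Section~\ref{sec:app} derives the following consequences, along with applications to rank predictions and to Dijkstra's algorithm.

\begin{corollary}\label{cor:all}
For every word length, $n$ integers can be sorted deterministically in linear space and $O\big(n\sqrt{\log\log n}+n\log(2+(\log^2n)/w)\big)$ time.
\end{corollary}

\begin{corollary}\label{cor:pq}
For every fixed $\eps>0$, there is a deterministic linear-space priority queue whose operations all take $O(1)$ worst-case time as long as it holds at most $2^{w^{1/2-\eps}}$ keys.
\end{corollary}

\begin{table}[h]
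\centering
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Algorithm} & Word length & Time per key & Deterministic\\ \hline
Han and Thorup \cite{HT} & any & $O(\sqrt{\log\log n})$ & no\\ \hline
Signature sort \cite{AHNR} & $\ge\log^{2+\eps}n$ & $O(1)$ & no\\ \hline
Domingues \cite{Do} & $\Omega(\log^2n)$ & $O(1)$ & no\\ \hline
Han \cite{Han} & any & $O(\log\log n)$ & yes\\ \hline
Dynamic fusion trees \cite{PT} & $n^{\Omega(1)}$ & $O(1)$ & yes\\ \hline
Theorem~\ref{thm:main} & $\ge\log^{2+\eps}n$ & $O(1)$ & yes\\ \hline
Corollary~\ref{cor:all} & $\ge\log^2n/2^{O(\sqrt{\log\log n})}$ & $O(\sqrt{\log\log n})$ & yes\\ \hline
\end{tabular}
\caption{Time per key for sorting in linear space, and hence per priority queue update.}
\end{table}

We do not obtain linear time for every word length, which remains open even with randomness. Accordingly, we answer the question of \cite{BC} for queues of the size allowed by Corollary~\ref{cor:pq}, but not when $n=N^{\Omega(1)}$ and $w=\Theta(\log N)$.

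\paragraph{Approach}
Signature sort views keys as strings and uses a hash function that separates their characters. An adversary can make any fixed hash function constant on the input, and can also make any fixed sample unrepresentative. We therefore begin with a weaker goal, which is to find the prefixes shared by many keys.

We arrange the input positions in a tree of blocks and give each block its own hash function. Each key is hashed by the functions of all blocks containing it. A frequent prefix is then hashed many times under many different functions, so a sparse sample of the sorted hash values contains many of its hashes. Apart from exceptions that cover few keys, enough of these lie close together in the sample for the prefix to be decoded. This works even if no sampled key has that prefix. The decoded prefixes are so few that we can afford to construct a perfect hash function for them.

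\subsection{Related work}

\paragraph{Integer sorting and priority queues}
Han's deterministic $O(n\log\log n)$ bound \cite{Han} and the randomized $O(n\sqrt{\log\log n})$ bound of Han and Thorup \cite{HT} are the best known that hold for every $w$. The word length needed for expected linear time was lowered to $\Omega(\log^2n\log\log n)$ in \cite{BBN}. Domingues \cite{Do} recently lowered it to $\Omega(\log^2n)$, and by a further factor $\log\log\log n$ given fast Walsh--Hadamard circuits. These algorithms use random hashing. Deterministically, dynamic fusion trees \cite{PT} maintain an ordered set in linear space with $O(1+\log n/\log w)$ time per operation.

We take from \cite{AHNR} the recursion on the characters of a trie, and from \cite{AH} the sorting of short records packed into words. Building a hash function for a small set of splitters only is familiar from deterministic sorting and searching \cite{Han,BF}. Correcting a search on compressed keys by looking at the full keys is the method of fusion trees \cite{FW}.

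\paragraph{Heavy hitters and codes}
List recovery and expanders have been used to identify frequent items from sketches \cite{GNPRS,LNNT,LN}. There, all occurrences of an item are encoded alike. Here we have time to process only a small part of the encoding of each occurrence, so different occurrences must supply different parts. Our algebraic tool, Lemma~\ref{lem:alg}, is a version of Kopparty's decoding argument for multiplicity codes \cite{Ko} and of the expansion argument of Kalev and Ta-Shma \cite{KT}, which follows \cite{GUV}. The new ingredient is the way it is used in Theorem~\ref{thm:heavy}.

\section{Computing on packed words}\label{sec:words}

We assume that $w$ exceeds a large absolute constant, since otherwise $n\le2^w$ is bounded. Until Section~\ref{sec:proof}, we fix an integer $a\ge1$ and a power of two $r$ such that
\begin{equation}\label{eq:par}
r\ge\log^4w\qquad\text{and}\qquad r^8a^2\le w .
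\end{equation}
Let $K$ be the least power of two with $K\ge w$ and $K^r\ge2^{a+1}$. Note that $r\le K^{1/8}$. Let $C$ be a sufficiently large absolute integer constant. The exponents in $w^{O(1)}$ and $K^{O(1)}$ are absolute and do not depend on $C$. Our subroutines work on arrays of $m$ strings, where
\begin{equation}\label{eq:size}
K^C<m\le2^{a+1}.
\end{equation}
Thus an additive $K^{O(1)}$ term in time or space is $O(m)$.

\subsection{Standard operations}

\begin{lemma}\label{lem:packed}
After $w^{O(1)}$ preprocessing time:
\begin{enumerate}[label=(\roman*)]
\item a fixed permutation of the bits of $k\le w$ words can be applied in $O(k\log w)$ time;
\item $O(m)$ records of $O(r^4a)$ bits, packed into words, can be sorted in $O(m/r)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use a Bene\v{s} network. Each of its $O(\log w)$ layers exchanges selected pairs of bits at a common distance, a power of two. This takes $O(1)$ masks and shifts per word.

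For (ii), use the packed merge sort of Albers and Hagerup \cite{AH}. It sorts the records within a word in $O(\log^2w)$ time and merges packed lists in $O(\log w)$ time per word. There are $O(mr^4a/w)$ words and $O(a)$ rounds of merging. The time is $O(mr^4a^2\log^2w/w)$, which is $O(m/r)$ by \eqref{eq:par}.
\end{proof}

Packing and unpacking take $O(1)$ time per record. The length of the common prefix of two words can also be found in $O(1)$ time \cite{FW}.

\subsection{Strings as polynomials}\label{sec:poly}

Consider strings of $\lambda$ bits, where $\lambda$ is a power of two with $r^4a<\lambda\le w$. We cut each string into $r$ \emph{characters} of $\lambda/r$ bits, most significant first. A \emph{prefix} always consists of whole characters.

A sieve finds a prime $p\in[m/w,2m/w]$ in $O(m)$ time. By \eqref{eq:size}, we have $K^2<p<2^a$. Let $b$ be the largest power of two with $2^b\le p$. Then $p<2^{2b}$, and so $w\le2^b$. A character $c$ consists of $4d$ digits $c[0],\dots,c[4d-1]$ of $b$ bits, least significant first, where
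\begin{equation}\label{eq:d}
d=\frac{\lambda}{4rb}\ge\frac{r^3}{4}\ge2r^2\log w .
\end{equation}
We associate polynomials over $\F_p$ with a character $c$ and with a sequence $u=c_1\cdots c_t$ of $t\le r$ characters:
\[
g_{c,e}=\sum_{i<d}c[4i+e]\,X^i\quad(0\le e<4),
\qquad
F_u=\sum_{j=1}^t\sum_{e=0}^3X^{(4(j-1)+e)d}\,g_{c_j,e}.
\]
The degree of $F_u$ is less than $4dr\le K$. For fixed $t$, the map $u\mapsto F_u$ is injective, and $u$ can be read off the coefficients. We call the $4r$ polynomials $g_{c_j,e}$ of a string its \emph{strands}.

The next lemma computes many hash values of a string in constant amortized time.

\begin{lemma}\label{lem:hash}
Let $M\in\F_p[X]$ be monic of degree $1\le T\le2r^2$. Let $\Phi$ map a string to $O(r^3)$ field elements, each a given affine function of the coefficients of its strands reduced modulo $M$. After $w^{O(1)}$ preprocessing time, $\Phi$ can be evaluated on any $w$ strings in $O(w)$ total time. The output can be packed in any prescribed layout of $O(r^3a)$ words.
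\end{lemma}

\begin{proof}
Let $\alpha_i\in\{0,\dots,p-1\}$ be the coefficient of $X^{T-1}$ in $X^i\bmod M$. For a strand $g=\sum_{i<d}g_iX^i$, define the integers
\[
z_k=\sum_{i<d}g_i\alpha_{i+k}\qquad(0\le k<T).
\]
Modulo $p$, $z_k$ is the coefficient of $X^{T-1}$ in $X^kg\bmod M$, so it depends only on $g\bmod M$. This dependence is linear. It is triangular and invertible, because $\alpha_0=\dots=\alpha_{T-2}=0$ and $\alpha_{T-1}=1$. Hence $\Phi$ is an affine function of the $4rT$ values $z_k\bmod p$ of the string.

We compute the $z_k$ by multiplication. Put $\beta=2^{4b}$ and $P=\sum_{i=0}^{d+T-2}\alpha_i\beta^{d+T-2-i}$. The product $P\cdot\sum_ig_i\beta^i$ has no carries in base $\beta$, since $d\,2^bp<\beta$. It has fewer than $3d$ digits, and its digit in position $d+T-2-k$ is $z_k$. One shift and one mask of the string isolate strand $e$ of every third character, with consecutive coefficients $4b$ bits apart. These strands start $3d$ base-$\beta$ digits apart, so their products with $P$ do not overlap. Twelve multiplications, with results of at most $2w$ bits, therefore give all the $z_k$ of a string.

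After masking, a result occupies $T$ consecutive digits out of every $3d$. By \eqref{eq:d}, we can shift the results of $\log w$ strings by different multiples of $T$ digits and superimpose them without overlap. The results of $w$ strings then fit in $O(w/\log w)$ words. By Lemma~\ref{lem:packed}(i), we rearrange them in $O(w)$ time so that each word holds the same bit of the data of all $w$ strings.

One bitwise operation now evaluates a Boolean gate for all $w$ strings. Reducing the $z_k$ modulo $p$ and applying the affine map takes $O(r^6)$ arithmetic operations on $O(a)$-bit numbers, hence $O(r^6a^2)=O(w)$ gates. A last bit permutation produces the required layout in $O(r^3a\log w)=O(w)$ time.
\end{proof}

\section{Finding heavy prefixes}\label{sec:heavy}

\subsection{Hashing by derivatives}

Let $\Pol$ be the set of polynomials in $\F_p[X]$ of degree less than $K$. For $f\in\Pol$ and $y\in\F_p$, the \emph{hash of $f$ at $y$} is
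\[
J_y(f)=\big(f(y),f'(y),\dots,f^{(r-1)}(y)\big)\in\F_p^r .
\]
It is a linear function of $f\bmod(X-y)^r$. We need the following two properties, and prove them by the method of \cite{Ko,KT}. The first is used only in the analysis.

\begin{lemma}\label{lem:alg}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $S\subseteq\Pol$ with $|S|K^3<K^r$. One can declare, for each $f\in S$, fewer than $K^3$ points of $\F_p$ \emph{bad} and the others \emph{good}, so that the following holds. For every $(y,z)\in\F_p\times\F_p^r$, there are at most $K^2$ polynomials $f\in S$ such that $y$ is good for $f$ and $J_y(f)=z$.
\item Given $L<K^r$ pairs in $\F_p\times\F_p^r$, one can deterministically compute, in $(LK)^{O(1)}$ time, a list of at most $LK^2$ polynomials. It contains every $f\in\Pol$ such that $(y,J_y(f))$ is a given pair for at least $K^3$ distinct points $y$.
\end{enumerate}
\end{lemma}

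\begin{proof}
Let $Q\in\F_p[Z_0,\dots,Z_{r-1}]$ be nonzero, of degree less than $K$ in each variable. Its total degree is less than $K^2$. For $f\in\Pol$, the polynomial $Q[f]=Q(f,f',\dots,f^{(r-1)})$ has degree less than $K^3$. We first study the solutions $f\in\Pol$ of $Q[f]=0$.

Set $Q_0=Q$. As long as $Q_i$ is not constant, let $Q_{i+1}$ be its partial derivative in the variable of highest index occurring in it. Since $p>K$, the sequence ends in a nonzero constant after fewer than $K^2$ steps. The \emph{type} of a solution $f$ is the least $i$ with $Q_{i+1}[f]\ne0$. Thus $Q_i[f]=0$. Declare the roots of $Q_{i+1}[f]$ bad for $f$. There are fewer than $K^3$ of them.

We claim that $f$ is determined by its type $i$, any good point $y$, and $z=J_y(f)$. Let $Z_j$ be the variable of highest index in $Q_i$, and write $f=\sum_sf_s(X-y)^s$. The coefficients $f_0,\dots,f_j$ are given by $z$. Let $e\ge1$ with $j+e<K$, and suppose that we know $g=\sum_{s<j+e}f_s(X-y)^s$. Modulo $(X-y)^{e+1}$, the derivatives of $f$ and $g$ of order less than $j$ agree, while
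\[
f^{(j)}\equiv g^{(j)}+\frac{(j+e)!}{e!}\,f_{j+e}\,(X-y)^e .
\]
Since $2e\ge e+1$, expanding $Q_i$ in its last variable gives
\[
0=Q_i[f]\equiv Q_i[g]+Q_{i+1}(z)\,\frac{(j+e)!}{e!}\,f_{j+e}\,(X-y)^e\pmod{(X-y)^{e+1}}.
\]
Here $Q_{i+1}(z)\ne0$ because $y$ is good, and $(j+e)!\ne0$ because $j+e<p$. This determines $f_{j+e}$, and the claim follows by induction. The reconstruction takes time polynomial in $K$ and in the number of monomials of $Q$, as $\log p\le K$.

For (i), the conditions $Q[f]=0$ for $f\in S$ are at most $|S|K^3$ homogeneous linear equations in the $K^r$ coefficients of $Q$. Take a nonzero solution. By the claim, each pair $(y,z)$ accounts for at most one polynomial of each type.

For (ii), choose any $L+1$ monomials of degree less than $K$ in each variable. Gaussian elimination gives a nonzero combination $Q$ of them that vanishes at $z$ for every given pair $(y,z)$. If $f$ agrees with the pairs at $K^3$ distinct points, then $Q[f]$ has $K^3$ roots, so $Q[f]=0$. One of these points is good for $f$. It therefore suffices to run the reconstruction for every given pair $(y,z)$ and every $i$ with $Q_{i+1}(z)\ne0$.
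\end{proof}

\subsection{Sorting, sampling and decoding}

We are given $m$ strings as in Section~\ref{sec:poly}, and a power $\Gamma$ of $K$ with $K^C\le\Gamma<m$. A nonempty prefix is \emph{heavy} if more than $\Gamma$ of the strings begin with it. Put $\tau=\Gamma/K^9$.

For $0\le j\le r$, cut the input array into consecutive \emph{blocks of level $j$}, each of $\tau K^{r-j}$ strings except possibly the last. The blocks form a tree with a single root and at most $K$ children per node. Blocks of different levels count as different nodes, even if they contain the same strings. There are at most $2(r+1)m/\tau\le p$ blocks, so we can give each block $B$ its own point $y_B\in\F_p$.

Suppose that a string lies in the blocks $B_0\supseteq\dots\supseteq B_r$, and that its first $t$ characters are $u$. Its \emph{$t$-signature} is
\[
\big(y_{B_0},\,J_{y_{B_0}}(F_u),\ y_{B_1},\,J_{y_{B_1}}(F_u),\ \dots,\ y_{B_r},\,J_{y_{B_r}}(F_u)\big).
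\]
We regard it both as a record of $O(r^2a)$ bits and as a sequence of $r+1$ point--hash pairs.

\begin{algorithm}[h]
\caption{Finding heavy prefixes}\label{alg:heavy}
$V\gets\emptyset$\;
\For{$t=1,\dots,r$}{
Sort the $m$ $t$-signatures lexicographically, and mark every $\tau$-th one\;
Cut the sorted list into \emph{segments} of $\Gamma$ signatures, the last possibly shorter\;
\For{each segment}{
Apply Lemma~\ref{lem:alg}(ii) to all the pairs in its marked signatures\;
For each output of the form $F_u$ with $u$ of $t$ characters, add $u$, padded with zeros, to $V$\;
}}
\end{algorithm}

\begin{theorem}\label{thm:heavy}
Algorithm~\ref{alg:heavy} takes $O(m)$ time and space, and returns a set $V$ of at most $K^{13}m/\Gamma$ strings. At most $m/K$ input strings have a heavy prefix that is not a prefix of any string of $V$.
\end{theorem}

\begin{proof}
\emph{Time and output size.}
All strings of a leaf block use the same $r+1$ points. Their signatures, for all $t$ together, consist of $O(r^3)$ affine functions of their strands modulo $\prod_{j=0}^r(X-y_{B_j})^r$. This modulus has degree at most $2r^2$. Lemma~\ref{lem:hash} thus produces the $r$ packed arrays of signatures in time $O(m)+\lceil m/\tau\rceil w^{O(1)}=O(m)$. By Lemma~\ref{lem:packed}(ii), the $r$ sorts take $O(m)$ time in total.

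Over all $t$, there are at most $2rm/\Gamma$ segments. Each supplies at most $(r+1)K^9<K^r$ pairs and is decoded in $K^{O(1)}$ time. As $\Gamma\ge K^C$, decoding takes $O(m)$ time. Moreover, $|V|\le2r(r+1)K^{11}m/\Gamma\le K^{13}m/\Gamma$.

\medskip\noindent\emph{Blocks and intervals of a heavy prefix.}
Fix $t$, and identify each string with the polynomial of its first $t$ characters. Let $n_f$ be the number of occurrences of $f$, and let $S=\{f:n_f>\Gamma\}$. Since $|S|K^3<m\le K^r$, Lemma~\ref{lem:alg}(i) applies to $S$. We call a block $B$ good or bad for $f$ according to whether $y_B$ is.

For $f\in S$, let $W(f)$ be the set of blocks containing at least $\tau$ occurrences of $f$. It contains the root and is closed under taking ancestors. Charge each occurrence to the deepest block of $W(f)$ that contains it. A leaf is charged at most $\tau$ times. Any other block is charged fewer than $\tau$ times for each child outside $W(f)$. Hence
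\begin{equation}\label{eq:count}
n_f\le K\tau\,|W(f)| .
\end{equation}

For a block $B$, let $I(B,f)$ be the set of input strings whose signature begins with the pairs $(y_A,J_{y_A}(f))$, where $A$ runs along the path from the root to $B$. These strings form an interval of the sorted list. They all lie in $B$, and they include all occurrences of $f$ in $B$. If $B$ is a descendant of $A$, then $I(B,f)\subseteq I(A,f)$. Here a block counts as its own descendant.

If $B\in W(f)$, then $I(B,f)$ has at least $\tau$ elements, so it contains a marked signature. This signature contains the pair $(y_B,J_{y_B}(f))$, whether or not its string is an occurrence of $f$.

\medskip\noindent\emph{A missed prefix has long intervals.}
Let $\Top(f)$ consist of the blocks of $W(f)$ that are good for $f$ and have only bad proper ancestors. Either the root is its only member, or every member is a child of a bad block. Thus $|\Top(f)|\le K^4$. Every block of $W(f)$ is bad or is a descendant of a member of $\Top(f)$.

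Suppose that $f\in S$ is \emph{missed}, meaning that no segment outputs it. By Lemma~\ref{lem:alg}(ii), each segment supplies the pair $(y_B,J_{y_B}(f))$ for fewer than $K^3$ blocks $B$. Let $A\in\Top(f)$. For every descendant $B\in W(f)$ of $A$, this pair is supplied by a segment meeting $I(A,f)$. There are at most $|I(A,f)|/\Gamma+2$ such segments. Therefore
\[
|W(f)|\le K^3+K^3\sum_{A\in\Top(f)}\left(\frac{|I(A,f)|}{\Gamma}+2\right)
\le3K^7+\frac{K^3}{\Gamma}\sum_{A\in\Top(f)}|I(A,f)| .
\]
Substitute this into \eqref{eq:count}. Since $\Gamma=\tau K^9$, the first term contributes $3K^8\tau\le\Gamma/2<n_f/2$, and we obtain
\begin{equation}\label{eq:missed}
n_f\le\frac{2}{K^5}\sum_{A\in\Top(f)}|I(A,f)| .
\end{equation}

\medskip\noindent\emph{The intervals overlap little.}
An input string lies in $r+1$ blocks $A$. If it belongs to $I(A,f)$, then its hash at $y_A$ equals $J_{y_A}(f)$. By Lemma~\ref{lem:alg}(i), for each $A$ this happens for at most $K^2$ polynomials $f\in S$ for which $A$ is good. Summing \eqref{eq:missed} gives
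\[
\sum_{f\text{ missed}}n_f\le\frac{2}{K^5}\,(r+1)K^2m\le\frac{m}{K^2}.
\]
Summing over the $r\le K$ values of $t$ proves the theorem.
\end{proof}

\section{Sorting}\label{sec:sort}

\subsection{Locating strings in a small trie}

The \emph{trie} of a set $V$ has a node for each prefix of a string of $V$, including the empty prefix. Its edges are labeled by characters. The \emph{exit node} of a string is its longest prefix in the trie. If this is not the whole string, the next character is its \emph{exit character}.

\begin{lemma}\label{lem:locate}
If $|V|\le K^{13-C}m$, then the trie of $V$ and the exit nodes of $m$ given strings can be computed in $O(m)$ time and space.
\end{lemma}

\begin{proof}
The case $V=\emptyset$ is trivial. Otherwise, we can afford $K^{O(1)}$ time for each string of $V$. We build the trie by comparison sorting, and store with each string of $V$ pointers to the nodes of all its prefixes.

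We first construct a hash function that is injective on the characters occurring in $V$. There are fewer than $m^2\le K^{2r}$ pairs of distinct such characters. A point $y$ \emph{separates} $c$ and $c'$ if $F_c(y)\ne F_{c'}(y)$. Fewer than $K$ points fail to separate a given pair. So for any collection of pairs, some $y\in\{0,\dots,K^2-1\}$ leaves at most a $1/K$ fraction unseparated. Choosing the best point $2r$ times gives $y_1,\dots,y_{2r}$ such that
\[
h(c)=\big(F_c(y_1),\dots,F_c(y_{2r})\big)
\]
is injective on these characters. To evaluate a candidate point, we sort the characters by their values at it and at the points already chosen, and count the tied pairs. The construction takes $|V|K^{O(1)}$ time.

Next we compute $h(c_1)\cdots h(c_r)$ for every given string and every string of $V$, using Lemma~\ref{lem:hash} with $M=\prod_i(X-y_i)$. We append indices to these records and sort them by Lemma~\ref{lem:packed}(ii). Two scans find, for each given string $x$, the nearest string of $V$ on each side in this order. One of the two, say $z$, shares at least as many leading hashed characters with $x$ as any other string of $V$.

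Let the exit node $v$ of $x$ have $t$ characters, and let $z'\in V$ begin with $v$. Then $z'$, and hence $z$, agrees with $x$ on the first $t$ hashed characters. Since $h$ is injective on the characters of $z$ and $z'$, the string $z$ also begins with $v$. No string of $V$ shares a longer prefix with $x$. We therefore find $v$ in $O(1)$ time by computing the true common prefixes of $x$ with its two neighbors.
\end{proof}

\subsection{Splitting into small parts}

A \emph{$\Gamma$-partition} of an array divides it into a sequence of parts with two properties. Every element of a part is strictly smaller than every element of the next part. Every part either has at most $\Gamma$ elements or is \emph{constant}, that is, consists of equal elements. To \emph{resolve} a part is to merge sort it and replace it by its classes of equal elements.

For a power of two $\lambda\le w$, let $i(\lambda)$ be the least integer $i\ge1$ with $\lambda\le r^{i+3}a$. If $i(\lambda)>1$, then $i(\lambda/r)=i(\lambda)-1$. Put $\Gamma_i=K^{Ci}$ and $D=\log w/\log r$. By \eqref{eq:par}, we have $D\ge8$ and $i(w)\le D$.

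\begin{algorithm}[h]
\caption{$\Split(\mathcal A,\lambda)$}\label{alg:split}
\SetKwInput{Input}{Input}
\Input{An array $\mathcal A$ of $m$ strings of $\lambda$ bits; let $i=i(\lambda)$}
\lIf{$m\le\Gamma_i$}{return $\mathcal A$ as a single part}
\lIf{$i=1$}{sort $\mathcal A$ by packed sorting and return its classes of equal strings}
Compute $V$ by Algorithm~\ref{alg:heavy} with $\Gamma=\Gamma_i$, then its trie and all exit nodes\;
$\mathcal A'\gets$ the exit characters of the strings, together with the label of each trie edge\;
Call $\Split(\mathcal A',\lambda/r)$\;
Resolve every nonconstant part of $\mathcal A'$ that contains an edge label\;
Group the strings of $\mathcal A$ by exit node and by the part containing their exit character\;
Order the groups by traversing the trie\;
Resolve every nonconstant group of more than $\Gamma_i$ strings, and return the result\;
\end{algorithm}

Elements carry their indices, so equal characters of different origins remain distinguishable. A string with no exit character equals a leaf of the trie. Such strings form one constant group per leaf.

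\begin{lemma}\label{lem:split}
Given $m_0\le2^a$ keys, $\Split(\cdot,w)$ returns a $\Gamma_{i(w)}$-partition in $O(m_0D)$ time and $O(m_0)$ space.
\end{lemma}

\begin{proof}
In a call that passes the first two lines, the trie has at most
\begin{equation}\label{eq:edges}
r|V|\le\frac{K^{14}m}{\Gamma_i}\le\frac{m}{K\,\Gamma_{i-1}}
\end{equation}
edges. Hence $|\mathcal A'|\le(1+1/K)m$. There are at most $D\le\log w$ nested calls, so every array has at most $2m_0\le2^{a+1}$ elements. Thus \eqref{eq:size} holds in every call that passes the first line, and $\lambda>r^4a$ holds in every call that passes the second.

We show by induction on $i$ that a call returns a $\Gamma_i$-partition and takes $O(m)$ time apart from its recursive call. For $i=1$, this follows from Lemma~\ref{lem:packed}(ii). Let $i>1$. Line~3 takes $O(m)$ time by Theorem~\ref{thm:heavy} and Lemma~\ref{lem:locate}. The parts resolved in line~6 have at most $\Gamma_{i-1}$ elements each, and at most $m/K$ in total by \eqref{eq:edges}. Merge sorting them takes $O(ma/K)=O(m)$ time.

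For lines~7 and~8, scan the parts of $\mathcal A'$ in order. Append each exit character to a list at the exit node of its string, and each edge label to the list at the parent endpoint of its edge. In each list, the entries from one part form a consecutive run. The characters of each run are strictly smaller than those of the next.

After line~6, any part containing an edge label is constant. At a given node, the edge labels differ from each other and from all exit characters. So each run is either a single edge or a group of exiting strings. Traverse the trie by reading the runs of each node in order, descending at an edge and outputting a group otherwise. At a leaf, output its constant group if it is nonempty. This lists the groups in strictly increasing order in $O(m)$ time.

A group resolved in line~9 has more than $\Gamma_i>\Gamma_{i-1}$ strings, so its exit characters come from a constant part. Its strings thus share a prefix $vc$, where $v$ is their exit node and $c$ their exit character. This prefix is heavy and is not in the trie. By Theorem~\ref{thm:heavy}, these groups contain at most $m/K$ strings in total. Line~9 therefore takes $O(m)$ time, and its result is a $\Gamma_i$-partition.

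Finally, a call needs $O(m)$ working space. During its recursive call, it retains only the trie, its strings, and $O(a)$ bits per string. Stored in packed form, these occupy $O(m/K+m(\lambda+a)/w)$ words. The lengths $\lambda$ decrease geometrically and $Da\le w\le K$, so the total space is $O(m_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}
We refine an ordered partition of the keys in phases. At the start of phase $j$, every nonconstant part has at most $2^{a_j}$ keys. Initially there is one part, and $a_0=\lceil\log n\rceil$. Let $r_j$ be the largest power of two with $r_j^8a_j^2\le w$, and let $K_j$ and $D_j$ be the corresponding values of $K$ and $D$. Since $w$ is large and $\kappa\ge\log^{40}w$,
\[
r_0\ge\tfrac12(\kappa/4)^{1/8}\ge\kappa^{1/10}\ge\log^4w .
\]
We will see that $r_j$ increases, so \eqref{eq:par} holds in every phase.

Phase $j$ applies Lemma~\ref{lem:split} to each nonconstant part, in $O(nD_j)$ total time. Afterwards, the nonconstant parts have at most $2^{a_{j+1}}$ keys, where $a_{j+1}=C\lfloor D_j\rfloor\log K_j$.

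If $K_j=w$, these parts have at most $w^{CD_j}$ keys. We sort them with the dynamic fusion trees of \cite{PT} in $O(D_j)$ time per key, and stop.

Otherwise, the minimality of $K_j$ gives $\log K_j-1<(a_j+1)/r_j$, hence $\log K_j\le4a_j/r_j$. Using $\sqrt{r_j}\ge\log^2w\ge4C\log w$, we obtain
\[
a_{j+1}\le\frac{4Ca_j\log w}{r_j}\le\frac{a_j}{\sqrt{r_j}} .
\]
Thus $w/a_{j+1}^2\ge r_j^9$, and $r_{j+1}\ge r_j^{9/8}/2\ge r_j^{1.1}$. It follows that $D_{j+1}\le D_j/1.1$. Since $D_j\ge8$ in every phase, the process stops. It uses $O(n)$ space, and its total time is
\[
O\Big(n\sum_jD_j\Big)=O(nD_0)=O\left(n\,\frac{\log w}{\log\kappa}\right).
\]

If $w\ge\log^{2+\eps}n$, then $\kappa\ge w^{\eps/(2+\eps)}$. This exceeds $\log^{40}w$ unless $w$, and hence $n$, is bounded in terms of $\eps$. The time is therefore $O(n)$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Sorting with shorter words}

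Han and Thorup \cite[Theorem~7]{HT} show that a $\sqrt n$-partition of $n$ word integers can be computed deterministically in linear time and space (see also \cite[Theorem~1.4]{Do}). We combine this with Theorem~\ref{thm:main}, as is done with randomized sorting in \cite{HT,BBN,Do}.

\begin{proof}[Proof of Corollary~\ref{cor:all}]
If $w\ge\log^3n$, Theorem~\ref{thm:main} gives linear time. Otherwise $\log w=O(\log\log n)$. Apply the partition repeatedly to the nonconstant parts, for
\[
k=\left\lceil\sqrt{\log w}+\tfrac12\log\big(2+(\log^2n)/w\big)\right\rceil
\]
rounds. This takes $O(nk)$ time. A remaining nonconstant part of size $s$ has $\log s\le2^{-k}\log n$, so $w/\log^2s\ge4^{\sqrt{\log w}}\ge\log^{40}w$ for large $w$. Theorem~\ref{thm:main} sorts it in $O(s\sqrt{\log w})$ time.
\end{proof}

\subsection{Priority queues}

Thorup \cite{Th} gives a deterministic linear-space reduction with the following guarantee. If up to $n$ word integers can be sorted in $S(n)$ time per key, with $S$ nondecreasing, then a queue holding at most $n$ keys supports Insert and Delete in $O(S(n))$ worst-case time, and FindMin in constant time.

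\begin{proof}[Proof of Corollary~\ref{cor:pq}]
We may assume $\eps<1/2$. If $\log n\le w^{1/2-\eps}$, then $w\ge\log^{2+\eps}n$, so $S(n)=O(1)$ by Theorem~\ref{thm:main}. ExtractMin and DecreaseKey each take two of the operations provided by the reduction.
\end{proof}

\paragraph{Rank predictions}
For queues of this size, perfect predictions give constant time per operation, however large $N$ is. More generally, we have the following.

\begin{corollary}
Fix $\eps>0$, and suppose that an integer $\eta\ge\max_u|R(u)-\widehat R(u)|$ is given. There is a deterministic linear-space priority queue with rank predictions whose operations take $O(\log(\eta+2))$ worst-case time while it holds at most $2^{w^{1/2-\eps}}$ keys.
\end{corollary}

\begin{proof}
Let the \emph{front} consist of the $2\eta+1$ elements with the smallest predicted ranks, with ties broken arbitrarily, or of all elements if there are fewer. Store the front both in a binary heap ordered by key and in an integer max-queue ordered by predicted rank. Store the other elements in an integer min-queue ordered by predicted rank. An insertion or deletion changes the front by $O(1)$ elements. By Corollary~\ref{cor:pq}, it takes $O(\log(\eta+2))$ time.

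Let $u$ be the smallest key present. Every present key $v$ with $\widehat R(v)\le\widehat R(u)$ satisfies $R(u)\le R(v)\le R(u)+2\eta$. There are at most $2\eta+1$ such keys, including $u$. Hence $u$ is in the front, and it is the minimum of the binary heap.
\end{proof}

Compared with the $O(\log\log N+\log(\eta+2))$ bound of \cite{BC}, this removes the dependence on $N$, the randomization and the amortization. Unlike their queue, ours restricts $n$ and needs a valid error bound in advance.

\subsection{Dijkstra's shortest path algorithm}

Consider a directed graph with $n$ nodes, $m$ edges and nonnegative $w$-bit integer weights. Dijkstra's algorithm performs $O(n+m)$ queue operations and holds at most $n$ keys. Each key fits in $2w$ bits, and words of that length can be simulated with constant overhead. Theorem~\ref{thm:main} and Thorup's reduction therefore give all distances from a source, in sorted order, in deterministic $O(n+m)$ time and space whenever $w\ge\log^{2+\eps}n$.

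\end{document}
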